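\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\theoremstyle{remark}\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\Ms}{M^\star}
\newcommand{\Us}{U^\star}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ns}[1]{\|#1\|_\star}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Making unknown noise Gaussian: Eigenvector estimation and inference with arbitrary eigen-gaps under heteroscedasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
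\maketitle

\begin{abstract}
Inference for the eigenvectors of a noisy low-rank matrix is best understood when the noise is homoscedastic and Gaussian. This paper shows that the case in which every entry has its own unknown noise distribution reduces to that one.

Suppose an incoherent symmetric matrix $\Ms$ is observed once, with independent centered noise of variance at most $\sigma^2$. We construct a randomized polynomial-time oracle that answers adaptive, delocalized matrix--vector queries. Up to $n^{-1/5}$ in \emph{total variation}, its answers are those of $\Ms+(1+o(1))\sigma G$, where $G$ is a GOE matrix. Throughout the supercritical regime, we can then generate eigenvalues and eigenvectors whose entire joint law is that of the Gaussian model. The reduction (1) needs no eigen-gap, (2) needs no asymmetry or second sample, and (3) allows sparse noise and polynomially growing rank. Every estimator, test and confidence set based on the leading eigenpairs keeps its Gaussian performance. As examples, we obtain confidence regions of asymptotically exact level for all directions and all gaps, and a dimension-free rate for polynomial functionals of an eigenvector.
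\end{abstract}

\tableofcontents

\section{Introduction}

Network analysis and matrix completion both lead to the model
\begin{equation}\label{eq:model}
M=\Ms+H,\qquad \Ms=\sum_{l=1}^r\lambda_l^\star u_l^\star u_l^{\star\top}=\Us\Lambda^\star U^{\star\top}\in\mathbb R^{n\times n},
\end{equation}
in which the entries of $H$ are centered and independent up to symmetry. Their distributions differ from entry to entry and are not known. From one copy of $M$, one wants accurate statements about individual eigenvectors, together with valid measures of uncertainty.

\subsection{Motivation and challenges}

\paragraph{Small gaps with symmetric data.}
If the noise level is $\sigma$, the Davis--Kahan theorem requires an eigen-gap of order $\sigma\sqrt n$, while the statistical limit is of order $\sigma$. Cheng, Wei and Chen \cite{CWC} nearly reached this limit under heteroscedastic noise, by assuming that $H_{ij}$ and $H_{ji}$ are independent. Symmetric data are harder, because unequal variances systematically rotate the empirical eigenvectors \cite{LWW}. The optimal small-gap results for symmetric data \cite{LCPC,Agt} assume homoscedastic Gaussian noise.

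\paragraph{A new analysis for every functional.}
The confidence intervals of \cite{CWC} concern linear forms along restricted directions. That paper leaves open general directions, polynomial functionals, eigenspaces, and the dependence on rank and condition number, and it asks for a common framework. In the Gaussian model, such questions can be approached through rotational invariance or through simulation. Neither tool is available when there are about $n^2/2$ unknown distributions, each observed once.

\subsection{Overview of the approach and contributions}

\paragraph{Completing the noise.}
We add artificial noise to each product $Mv$, chosen so that the \emph{total} noise is Gaussian. The starting point is the identity $\E\prod_{i<j}(1+H_{ij}z_{ij})=1$, which holds for every $z$ and every noise distribution. Multiplying a Gaussian density in $z$ by this product gives a conditional ``density'' for $z$ given $H$, and the resulting marginal of $z$ is exactly Gaussian. This density takes negative values, so it cannot be sampled. However, a spectral method sees only a few products $zv$. We show that once the unseen directions are integrated out, the density can be sampled with negligible error, as soon as the Gaussian variance slightly exceeds $\sigma^2$.

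\paragraph{Contributions.}
\begin{itemize}
\item Any procedure that makes adaptive delocalized queries can be run on a simulated Gaussian matrix with the same signal and noise level $(1+\eps)\sigma$. This holds at every signal strength, and the factor $1$ is optimal (Theorem~\ref{thm:main}).
\item Above the Baik--Ben Arous--P\'ech\'e (BBP) threshold, one can sample the leading eigenpairs of the Gaussian model (Theorem~\ref{thm:pca}). The guarantee is in total variation, so it covers all functionals at once.
\item We derive confidence regions that need no condition on directions or gaps (Corollary~\ref{cor:ci}), and estimate polynomial functionals with error $O(\sigma/\text{gap})$ (Theorem~\ref{thm:poly}).
\end{itemize}

\subsection{Notation}

We write $\|A\|$, $\|A\|_{\rm F}$, $\|A\|_\infty$, $\|A\|_{2,\infty}$ and $\|A\|_1$ for the spectral norm, the Frobenius norm, the largest absolute entry, the largest row length and the largest absolute row sum. The entrywise product is $\circ$. The $i$th row of $V$, viewed as a column, is $V_i$. The symbols $\lesssim$ and $O(\cdot)$ hide absolute constants.

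The space $\Sn$ of symmetric matrices carries the inner product
\[
\ip AB=\tfrac12\tr(AB)=\sum\nolimits_e c_eA_eB_e .
\]
Here $e$ runs over the pairs $i\le j$, with $c_e=1$ off the diagonal and $c_e=1/2$ on it. Euclidean norms, on $\Sn$ and on vectors, are written $|\cdot|$. A GOE matrix $G$ is a standard Gaussian vector of $\Sn$. The symmetric indicator matrix of the pair $e$ is $\one_e$.

\section{Problem formulation}

\paragraph{Model.}
In \eqref{eq:model}, the eigenvalues $\lambda^\star_1\ge\dots\ge\lambda_r^\star$ are nonzero, and $\lambda^\star_{\min}=\min_l|\lambda_l^\star|$. Fix $\eps\in(0,1/2]$ and put $\bar\sigma=(1+\eps)\sigma$. All parameters may depend on $n$.

\begin{assumption}\label{as:noise}
The matrix $H$ is symmetric, and the entries $H_e$ are independent and centered. For some $1\le q\le n$, they satisfy $c_e\E H_e^2\le\sigma^2$ and $|H_e|\le\sigma\sqrt{n/q}$.
\end{assumption}

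\begin{assumption}\label{as:size}
There is $\Gamma\ge\max\{\log n,1/\eps\}$ such that
\[
\|\Us\|_{2,\infty}^2\le\Gamma/n\qquad\text{and}\qquad(\log q)^2\ge C_0\log n\,\log\Gamma,
\]
where $C_0$ is a sufficiently large absolute constant.
\end{assumption}

For a network, $q$ plays the role of the degree. If $q\ge n^c$, then $\Gamma$ can be a small power of $n$, so the rank, the coherence and $1/\eps$ may all grow polynomially. If $\Gamma$ is polylogarithmic, then $q$ can be as small as $\exp(C\sqrt{\log n\log\log n})=n^{o(1)}$.

\begin{remark}[Other models]
The asymmetric model of \cite{CWC} becomes ours on passing to $(M+M^\top)/2$, with $\sigma^2=\sigma_{\max}^2/2$. Rectangular matrices of comparable dimensions fall under Theorem~\ref{thm:main} by symmetric dilation.
\end{remark}

\begin{remark}[Unbounded noise]\label{rem:tail}
Put $B=\sigma\sqrt{n/q}$ and $m=\E[H_e1\{|H_e|>B\}]$. Define $H'_e=B\operatorname{sign}(m)$ with probability $|m|/(B+|m|)$, and $H'_e=H_e1\{|H_e|\le B\}$ otherwise. Then $H'_e$ is centered and bounded by $B$, and its variance is no larger than that of $H_e$. Moreover, $\PP(H'_e\ne H_e)\le2\E|H_e/B|^a$ for $a\ge1$. Hence a bound on the $(4+\delta)$th moments of $H_e/\sigma$ suffices. One takes $q$ to be a small power of $n$ and adds $o(1)$ to the errors below.
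\end{remark}

\begin{definition}[Query procedures]
A query procedure draws a random seed and then submits orthonormal vectors $v_1,v_2,\dots$, receiving an answer after each. The next query, and the decision to stop, are measurable functions of the seed and the previous answers. Its \emph{transcript} consists of the seed and the answers. When it is run on a matrix $A$, the answers are $Av_\ell$. It is \emph{$\Gamma$-delocalized} if the matrix $V=[v_1,\dots,v_\ell]$ always satisfies $\|V\|_{2,\infty}^2\le\Gamma/n$.
\end{definition}

Such a procedure makes at most $\Gamma$ queries. Orthonormality is no restriction, by Gram--Schmidt. If a procedure is delocalized only with probability $1-\eta$ in the Gaussian model, we stop it before the first violation, at a cost of $\eta$ in total variation.

\paragraph{Goal.}
Using only $M,\sigma,\eps$ and $\Gamma$, we want to answer queries as $\Ms+\bar\sigma G$ would.

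\section{Gaussian simulation}

\subsection{Simulation algorithm}

Rescale so that $\bar\sigma=1$. After $\ell$ queries, with $Q=VV^\top$, let
\[
P_\ell A=QA+AQ-QAQ,\qquad \Pi_\ell=P_\ell-P_{\ell-1},\qquad P_t=P_{\ell-1}+(t-\ell+1)\Pi_\ell\quad(\ell-1\le t\le\ell),
\]
where $P_0=0$. The operator $P_\ell$ is the orthogonal projection of $\Sn$ that keeps exactly the information in $AV$. For $X\in\Sn$ define
\[
\Psi_X(y)=\sum\nolimits_e\psi(c_eX_ey_e),\qquad\psi(x)=\log(1+x)-x .
\]
For a positive semidefinite operator $\Sigma$ on $\Sn$, write $\cL_\Sigma=\tr(\Sigma\nabla^2)$. Start from $\phi_0=\Psi_X$ and set
\begin{equation}\label{eq:rec}
(m+1)\phi_{m+1}=-\frac12\cL_\Sigma\phi_m-\frac12\sum_{m'+m''=m}\ip{\nabla\phi_{m'}}{\Sigma\nabla\phi_{m''}} .
\end{equation}
Equivalently, as power series at $s=0$,
\begin{equation}\label{eq:series}
\sum\nolimits_{m\ge0}s^m\phi_m=\log\big(e^{-s\cL_\Sigma/2}e^{\Psi_X}\big).
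\end{equation}
Finally, take $\Sigma=P_t$ and $L=\lceil\eps^{-1}\log^2n\rceil$, and put $F_X(t,y)=\sum_{m\le L}\phi_m(y)$.

\begin{center}
\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Algorithm 1: Noise completion.}
\begin{enumerate}
\item Let $\widehat M$ be the part of the eigen-decomposition of $M$ whose eigenvalues have modulus at least $\sqrt n\log n$. Set $\widehat H=M-\widehat M$ and $y_0=0$.
\item On receiving $v_\ell$, run the following diffusion, in which $W$ is a Brownian motion in $\Sn$:
\begin{equation}\label{eq:sde}
dy_t=\Pi_\ell\nabla F_{\widehat H}(t,y_t)\,dt+\Pi_\ell\,dW_t,\qquad\ell-1\le t\le\ell .
\end{equation}
\item Answer $(M+y_\ell)v_\ell$.
\end{enumerate}
\end{minipage}}
\end{center}

To keep the drift bounded, we set it to zero when $\|\widehat H\circ y_t\|_\infty>1/2$, and otherwise project it onto the Euclidean ball of radius $n$. Appendix~\ref{app:time} gives the discrete version of \eqref{eq:sde} that is actually run.

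The leading term is easy to interpret. If $\psi(x)$ were $-x^2/2$, the algorithm would add Gaussian noise whose covariance is the identity minus the empirical covariance of the real noise. The remaining terms correct the higher cumulants, and also the dependence between that empirical covariance and the noise.

\subsection{Theoretical guarantees}

\begin{theorem}[Gaussian simulation]\label{thm:main}
Under Assumptions~\ref{as:noise}--\ref{as:size}, consider any $\Gamma$-delocalized query procedure. Its transcript under Algorithm~1 is within total variation distance $n^{-1/5}$ of its transcript on $\Ms+\bar\sigma G$. The same holds for a discretization of Algorithm~1 that uses $n^{O(1)}$ operations.
\end{theorem}

Operations are counted in real arithmetic, with Gaussian sampling and eigen-decomposition as primitives. Let $[A]_r$ denote the part of the eigen-decomposition of $A$ that belongs to the $r$ eigenvalues of largest modulus.

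\begin{theorem}[Gaussian eigenpairs]\label{thm:pca}
Under Assumptions~\ref{as:noise}--\ref{as:size}, let $1\le d\le\Gamma$ be an integer, and suppose that
\[
\lambda^\star_{\min}\ge(1+\eps)\bar\sigma\sqrt{dn}\qquad\text{and}\qquad\|\Ms\|\le e^{\Gamma}\sigma .
\]
A randomized polynomial-time algorithm with input $(M,r,d,\sigma,\eps,\Gamma)$ returns $\widetilde M_1,\dots,\widetilde M_d$ such that
\[
d_{\rm TV}\Big((\widetilde M_j)_{j\le d},\ \big([\Ms+\bar\sigma\sqrt d\,G_j]_r\big)_{j\le d}\Big)\le2n^{-1/5},
\]
where $G_1,\dots,G_d$ are independent GOE matrices.
\end{theorem}

The algorithm is subspace iteration on top of Algorithm~1, followed by a tiny perturbation. The main case is $d=1$, and we discuss it now.

\begin{itemize}
\item \emph{Transfer of guarantees.} For any decision rule and any loss with values in $[0,1]$, the risk from using $\widetilde M_1$ differs from the Gaussian risk by at most $2n^{-1/5}$. The rule need not be smooth, and it may involve all $nr$ eigenvector coordinates.
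\item \emph{Eigen-gaps.} The eigenvalues $\lambda_l^\star$ may be arbitrarily close, or equal. Gaussian perturbation bounds for the eigenspace of any cluster therefore apply unchanged.
\item \emph{Signal strength.} As $\eps\to0$, the lower bound on $\lambda_{\min}^\star$ tends to the BBP threshold $\sigma\sqrt n$. The upper bound on $\|\Ms\|$ allows super-polynomial condition numbers.
\end{itemize}

\subsection{Optimality of the noise level}

No method can simulate a level $\bar\sigma\le(1-c)\sigma$ with vanishing error. To see this, take $v=n^{-1/2}(1,\dots,1)^\top$ and $\Ms=\lambda vv^\top$ with $\lambda\in\{\sigma,2\sigma\}$. Let $H=\sigma G$, which is allowed by Remark~\ref{rem:tail}. The statistic $v^\top Mv\sim N(\lambda,2\sigma^2)$ is sufficient, whereas one simulated query would produce $N(\lambda,2\bar\sigma^2)$. This would increase the total variation distance between the two hypotheses, which is impossible.

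\section{Estimation and uncertainty quantification}

\subsection{Confidence regions}

Let $B\in\mathbb R^{n\times m}$ be any fixed matrix of directions, and put $\theta^\star=(\Lambda^\star,B^\top\Us)$. Apply Theorem~\ref{thm:pca} with $d=1$. Write $\widetilde M_1=\widetilde U\widetilde\Lambda\widetilde U^\top$, giving the eigenvectors independent random signs, and set $\widetilde\theta=(\widetilde\Lambda,B^\top\widetilde U)$.

\begin{corollary}\label{cor:ci}
Under the assumptions of Theorem~\ref{thm:pca}, the law of $\widetilde\theta$ is within $2n^{-1/5}$ of a known law $\mathsf P_{\theta^\star}$, whose only unknown parameter is $\theta^\star$. Choose sets $\mathcal A_\theta$ with $\mathsf P_\theta(\mathcal A_\theta)=1-\alpha$. Then $\{\theta:\widetilde\theta\in\mathcal A_\theta\}$ contains $\theta^\star$ with probability $1-\alpha\pm2n^{-1/5}$, uniformly over $B$ and over all eigen-gaps.
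\end{corollary}

\begin{proof}
Two signals with the same $\theta^\star$ give the same Gram matrix of $[B,\Us]$. They are therefore related by an orthogonal map that fixes $B$. The GOE is invariant under this map, and Theorem~\ref{thm:pca} finishes the proof.
\end{proof}

For one direction, this leaves a model with $2r$ parameters that can be simulated. The level is exact for $\theta^\star$ as a whole, and projecting the region onto a single coordinate gives a conservative set.

Theorem~\ref{thm:main} also permits inference after selection. Let $A$ stand for the simulated matrix. Draw a GOE matrix $G'$ and fix $\tau>0$. The matrices $A_1=A+\tau\bar\sigma G'$ and $A_2=A-\bar\sigma G'/\tau$ are independent in the Gaussian model, and a product with either costs one query. Choose unit vectors $a,b$ by any analysis of $A_1$, such as spectral clustering, keeping all queries (including $b$) delocalized. With $z_{1-\alpha/2}$ the normal quantile, the interval
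\[
a^\top A_2b\ \pm\ z_{1-\alpha/2}\,\bar\sigma\sqrt{(1+\tau^{-2})\big(1+(a^\top b)^2\big)}
\]
covers $a^\top\Ms b$ with probability $1-\alpha\pm n^{-1/5}$.

\subsection{Polynomial functionals}

Let $f(u)=T(u,\dots,u)$, where $T$ is a $d$-linear form bounded by $1$ on unit vectors. Apply Theorem~\ref{thm:pca} with $d+1$ copies. Let $\tilde u_j$ be the eigenvector of the $l$th largest nonzero eigenvalue of $\widetilde M_j$, signed so that $\tilde u_j^\top\tilde u_1\ge0$. Define
\[
\widehat f=T(\tilde u_1,\dots,\tilde u_d)\big/(\tilde u_1^\top\tilde u_{d+1})^{d/2}.
\]
Let $\Delta_l^\star$ be the distance from $\lambda_l^\star$ to the other eigenvalues of $\Ms$, zero included.

\begin{theorem}[Polynomial functionals]\label{thm:poly}
For each $d$ there are constants $C_d,C_d'$ with the following property. Suppose that Assumptions~\ref{as:noise}--\ref{as:size} hold with $\Gamma\ge d+1$, and that
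\[
C_d\,\sigma\sqrt n\le\lambda^\star_{\min}\le\|\Ms\|\le e^\Gamma\sigma,\qquad\Delta_l^\star\ge C_d\,\sigma\sqrt{r+\log n}.
\]
Then for every $t\ge1$, with probability at least $1-t^{-2}-3n^{-1/5}$,
\[
\min\nolimits_\pm|\widehat f-f(\pm u_l^\star)|\le C'_d\,t\,\sigma/\Delta_l^\star .
\]
\end{theorem}

The error has no factor involving the dimension, rank, coherence or condition number. Already for linear forms, the rate $\sigma/\Delta_l^\star$ is unavoidable in the worst direction \cite[Theorem~3]{CWC}. In comparison, \cite{CWC} requires asymmetric noise and a gap of order $\sigma\kappa^2r^2\sqrt{\mu\log n}$, where $\kappa$ is the condition number and $\mu$ the coherence. Its bound is finer for special directions.

\section{Prior art}

The use of asymmetry to remove heteroscedastic bias goes back to \cite{CCF} and was developed for small gaps in \cite{CWC}. Bao, Cheong, Li and Qiu \cite{BCLQ} recently created asymmetry by splitting one symmetric sample at random, and obtained consistent estimates of spikes and overlaps. Liu, Wang and Wang \cite{LWW} quantified the bias of the ordinary eigenvectors. Limit laws for linear forms under heterogeneous noise appear in \cite{FFHL} for well-separated spikes. Landa et al.\ \cite{Landa} study the equalization of an unknown variance profile. These works analyze particular statistics or transformations. We know of no earlier result that reproduces the joint law of the Gaussian eigenpairs from noise with unknown distributions.

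Universality theorems for iterative methods \cite{BLM,LWF} compare a non-Gaussian matrix with a Gaussian one of matching variances, through averages of test functions. Theorem~\ref{thm:main} instead modifies the answers. In exchange it needs no matching moments, and it controls the entire transcript.

Our viewpoint is Le Cam's comparison of experiments \cite{LeCam}. Efficient reductions built from signed kernels were developed by Lou, Bresler and Pananjady \cite{LBP}, for known source distributions. Multilinear products are insensitive to the noise law, a fact that underlies McLeish's central limit theorem \cite{McL} and self-avoiding walk estimators \cite{DHS}. The drift in \eqref{eq:sde} is of F\"ollmer type \cite{Leh}. Truncating the logarithm of a partition function is Barvinok's device \cite{Bar}, and we control it with Cauchy's method of majorants. Splitting a Gaussian observation into independent copies is also known; see \cite{BBH,LDWR}.

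\section{Discussion}

For procedures based on delocalized matrix--vector products, unknown heteroscedastic noise is asymptotically no worse than Gaussian noise at the largest variance. Three limitations remain. First, the algorithm takes an upper bound $\sigma$ as input, and it does not profit from entries whose variance is much smaller. Second, the proof reaches degree $n^{o(1)}$, but not the logarithmic degree allowed in \cite{CWC}. Third, the constant $C_0$ and the exponent of the running time are large, so we make no claim of practicality. It would be useful to learn how much is achieved by the first few terms of \eqref{eq:rec}.

\appendix

\section{Preliminaries}

In Appendices~A and B we take $\bar\sigma=1$. Then $S^\star_e:=c_e\E H_e^2\le1-\eps$ and $|H_e|\le\sqrt{n/q}$. Set
\[
p=\frac{100\log n}{\log q},\quad\vartheta=q^{1/50},\quad R=\Gamma^{10},\quad R_1=\Gamma^{12},\quad s_1=1+\frac\eps{16},\quad b=\frac{10R}\eps .
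\]
By Assumption~\ref{as:size}, $n$ and $\Gamma$ exceed any prescribed absolute constant. Moreover,
\[
\Gamma\le q^{1/C_0},\qquad n^{1/p}=q^{1/100},\qquad q^{1/(2p)}\ge\Gamma^{C_0/200},\qquad s_1^{-L}\le n^{-20}.
\]

We use two standard tools. The first is Freedman's inequality \cite{Tro}. Consider a martingale of symmetric matrices of size at most $n$, started at zero, with increments bounded by $a$ and predictable quadratic variation bounded by $v$. With probability $1-n^{-10}$, its norm stays $\lesssim\sqrt{v\log n}+a\log n$ at all times.

The second concerns two diffusions of the form \eqref{eq:sde}, with bounded non-anticipating drifts $\beta,\beta'$ in the range of $\Pi_\ell$. Their laws satisfy
\begin{equation}\label{eq:girs}
d_{\rm TV}(\PP_\beta,\PP_{\beta'})\le\sqrt\delta+\PP_\beta\Big(\int|\beta-\beta'|^2dt\ge\delta\Big).
\end{equation}
Indeed, consider the process that follows $\beta'$ until the integral reaches $\delta$, and $\beta$ afterwards. By Girsanov's theorem and Pinsker's inequality, its law is within $\sqrt\delta/2$ of $\PP_\beta$. It agrees with $\PP_{\beta'}$ unless the switch occurs.

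\subsection{A norm adapted to the queries}

Fix $V=[v_1,\dots,v_\ell]$ with $\|V\|_{2,\infty}^2\le\Gamma/n$. Let $P=P_\ell$, $\Pi=\Pi_\ell$, and let $\cE$ be the range of $P$. We restrict all functions to $\cE$ and take gradients within $\cE$. We also complexify $\cE$, keeping $\ip\cdot\cdot$ bilinear and taking all norms Hermitian. Define
\[
\|Z\|_{(p)}=\Big(\frac1n\sum\nolimits_i|Z_i|^p\Big)^{1/p},\qquad\ns x=\|xV\|_{(p)}+\Gamma^3|x|/\sqrt n .
\]
Let $\cB(\rho)$ be the open ball of radius $\rho$ in this norm. Induced operator and multilinear norms are also written $\ns\cdot$.

For $x\in\cE$ and $Z=xV$, we have
\begin{equation}\label{eq:entry}
x_{ij}=Z_i^\top V_j+V_i^\top Z_j-V_i^\top(V^\top xV)V_j .
\end{equation}
Also $(PA)V=AV$, $|PA|\le\|AV\|_{\rm F}$ and $\|VV^\top\|_\infty\le\Gamma/n$. For symmetric $A$ and $x\in\cE$, these facts give
\begin{gather}
\|PA\|_\infty\le\frac{3\Gamma}n\|A\|_1,\qquad
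\ns{PA}\le(1+\Gamma^3)\|AV\|_{(p)}\le\frac{\Gamma^4}{\sqrt n}\|A\|_1,\qquad|P\one_e|^2\le\frac{2\Gamma}n,\label{eq:P}\\
\Gamma^{-4}\ns x\le\sqrt n\|x\|_\infty\le\Gamma q^{1/100}\ns x,\qquad|x|\le\sqrt n\ns x .\label{eq:norms}
\end{gather}
In particular, $\|y\|_\infty\le\vartheta/\sqrt n$ on $\cB(R_1)$.

Now let $t\in[\ell-1,\ell]$. The matrices $(P_tx)V$ and $xV$ differ only in the last column, by a multiple in $[0,1]$ of $\sum_{a<\ell}v_av_a^\top xv_\ell$. The entries of this vector are at most $\sqrt{2\Gamma/n}\,|x|$. Also, the entries of $g\sim N(0,P_t)$ have variance at most $8\Gamma/n$. Hence
\begin{equation}\label{eq:Pt}
\ns{P_t}\le s_1,\qquad\big(\E\ns g^4\big)^{1/2}\le\Gamma^{11}.
\end{equation}

\subsection{Regular matrices}

For $D\in\Sn$, write $K_i(D)=\sum_jD_{ij}V_jV_j^\top$ and $T_Dx=P(D\circ x)$. Given $X\in\Sn$, put $D_e=c_eX_e^2$. We call $X$ \emph{regular} if $\|X\|_\infty\le\sqrt{n/q}$ and if some $S\in\Sn$ with entries in $[0,1-\eps]$ satisfies
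\begin{equation}\label{eq:reg}
\|D\|_1\le2n,\qquad\|D-S\|\le nq^{-1/4},\qquad\max\nolimits_i\|K_i(D-S)\|\le q^{-1/4}.
\end{equation}
Regularity is preserved when columns are removed from $V$.

\begin{lemma}\label{lem:reg}
If $X$ is regular, then $\ns{T_D}\le1-\eps/2$, and $\ns{\nabla\Psi_X(y)+T_Dy}\le1/2$ for all $y\in\cB(R_1)$.
\end{lemma}

\begin{proof}
By \eqref{eq:entry}, for any $A\in\Sn$,
\[
\big((A\circ x)V\big)_i=K_i(A)\big(Z_i-V^\top xVV_i\big)+(\mathcal C_AZ)_i,\qquad(\mathcal C_AZ)_i:=\Big(\sum\nolimits_jA_{ij}V_jZ_j^\top\Big)V_i .
\]
Here $|V^\top xVV_i|\le\sqrt{2\Gamma/n}\,|x|$.

Take first $A=S$. Then $\|K_i(S)\|\le1-\eps$ and $|(\mathcal C_SZ)_i|\le\frac\Gamma n\sum_j|Z_j|\le\sqrt2\,\Gamma|x|/\sqrt n$. Since also $|T_Sx|\le(1-\eps)|x|$, we get $\ns{T_S}\le1-\eps+2\Gamma^{-2}$.

Next take $A=D-S$. In the norm $\|\cdot\|_{(\infty)}$, the operator $\mathcal C_A$ has norm at most $\Gamma\|A\|_1/n\le3\Gamma$. In the norm $\|\cdot\|_{(2)}$, it has norm at most $\Gamma\|A\|/n\le\Gamma q^{-1/4}$, because
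\[
\sum_i\Big\|\sum_jA_{ij}V_jZ_j^\top\Big\|_{\rm F}^2\le\|A\|^2\sum_j|V_j|^2|Z_j|^2 .
\]
By Riesz--Thorin interpolation, its norm in $\|\cdot\|_{(p)}$ is at most $3\Gamma q^{-1/(2p)}$. Thus \eqref{eq:P} gives
\[
\ns{T_{D-S}}\le(1+\Gamma^3)\big(q^{-1/4}+3\Gamma q^{-1/(2p)}\big)\le\Gamma^{-2},
\]
which proves the first claim.

For the second, $\nabla\Psi_X(y)+T_Dy=PA$ with $A_e=c_e^2X_e^3y_e^2/(1+c_eX_ey_e)$. On $\cB(R_1)$ we have $|X_ey_e|\le\vartheta/\sqrt q$, so $\|A\|_1\le4\vartheta^2\sqrt{n/q}$. By \eqref{eq:P}, $\ns{PA}\le4\Gamma^4\vartheta^2/\sqrt q\le1/2$.
\end{proof}

\subsection{Control of the truncated series}

The series \eqref{eq:series} need not converge at $s=1$. The next lemma shows that its first $L$ terms nevertheless decay geometrically.

\begin{lemma}\label{lem:maj}
Let $\phi_0$ be holomorphic on $\cB(R_1)$. Suppose that some linear map $T$ satisfies
\begin{equation}\label{eq:hyp}
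\ns T\le1-\eps/2,\qquad\sup\nolimits_{\cB(R_1)}\ns{\nabla\phi_0(y)+Ty}\le1 .
\end{equation}
Define $\phi_m$ by \eqref{eq:rec} with $\Sigma=P_t$, and put $h_m=\nabla\phi_m$. Then on $\cB(R)$,
\begin{equation}\label{eq:maj}
\sum_{m\le L}s_1^m\big(\ns{h_m}+R\ns{Dh_m}\big)\le b,\qquad\sum_{1\le m\le L}s_1^m|\phi_m|\le n^2 .
\end{equation}
Moreover, let $f_0$ be a holomorphic scalar function on $\cB(R_1)$, and define
\begin{equation}\label{eq:transport}
(m+1)f_{m+1}=-\tfrac12\cL_\Sigma f_m-\sum\nolimits_{m'+m''=m}Df_{m'}[\Sigma h_{m''}].
\end{equation}
Then $\sum_{m\le L}|f_m|\le2\sup_{\cB(R_1)}|f_0|$ on $\cB(R)$.
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:rec} shows that $h_m$ itself satisfies \eqref{eq:transport}. Fix $y\in\cB(R)$, and put $\gamma=1-\eps/2$. Define
\begin{align*}
w_{0,j}&=\Big(\frac{\mathrm e}{R_1-R}\Big)^j+\gamma R\,1\{j=0\}+\gamma\,1\{j=1\},\\
(m+1)w_{m+1,j}&=\frac{\Gamma^{11}}2(j+2)(j+1)w_{m,j+2}+s_1\sum_{m'+m''=m}\ \sum_{i\le j}(i+1)w_{m',i+1}w_{m'',j-i}.
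\end{align*}
We claim that $\ns{D^jh_m(y)}\le j!\,w_{m,j}$. For $m=0$, this is Cauchy's estimate on a polydisc with radii $(R_1-R)/j$. The inductive step follows from Leibniz's rule, from \eqref{eq:Pt}, and from $\cL_\Sigma h=\E D^2h[g,g]$ for $g\sim N(0,\Sigma)$.

Let $J=2L+1\le\Gamma^4$, and consider the polynomial $w(s,\rho)=\sum_{2m+j\le J}w_{m,j}s^m\rho^j$. The recursion for any of its coefficients involves only coefficients of $w$. Since $w$ has degree at most $J$ in $\rho$, we have $\partial_\rho^2w\le(J/\rho)\partial_\rho w$. So for $s\ge0$ and $\rho\ge R$,
\[
\partial_sw\le\tfrac12\Gamma^{11}\partial_\rho^2w+s_1w\,\partial_\rho w\le(R+s_1w)\,\partial_\rho w .
\]
Along the segment $\rho(s)=R+(s_1-s)b$, $0\le s\le s_1$, it follows that
\[
\frac d{ds}w(s,\rho(s))\le(R+s_1w-b)\,\partial_\rho w .
\]
Since $\rho(0)\le(R_1-R)/(2\mathrm e)$, we have $w(0,\rho(0))\le\gamma(2R+s_1b)+2$. Since $\gamma s_1^2\le1-\eps/3$, this gives
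\[
R+s_1w(0,\rho(0))\le3R+3+(1-\eps/3)b<b .
\]
Therefore $w$ is nonincreasing along the whole segment, and $w(s_1,R)\le b$. This is the first bound in \eqref{eq:maj}. The second follows from it by \eqref{eq:rec} and \eqref{eq:Pt}, using $|\ip x{x'}|\le n\ns x\ns{x'}$.

Finally, let $\bar f(s,\rho)=\sum_{2m+j\le J}\ns{D^jf_m(y)}s^m\rho^j/j!$. The same computation gives $\partial_s\bar f\le(R+s_1w)\partial_\rho\bar f$. So $\bar f$ is also nonincreasing along the segment. Cauchy's estimate bounds $\bar f(0,\rho(0))$ by $2\sup|f_0|$.
\end{proof}

\section{Proof for Gaussian simulation (Theorem~\ref{thm:main})}

\subsection{Proof outline}

We first analyze the \emph{ideal} algorithm, which uses $H$ in place of $\widehat H$ in \eqref{eq:sde}. We then restore $\widehat H$. Conditioning on the seed, we may assume that the query procedure is deterministic. Define
\[
\Phi_X(t,z)=\ip Xz-\tfrac12\ip X{P_tX}+F_X(t,z-P_tX).
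\]
The next lemma says that $e^{\Phi_X}$ almost solves the backward heat equation, and is almost affine in each entry of $X$.

\begin{lemma}\label{lem:id}
Let $X$ be regular, let $t\in[\ell-1,\ell]$, and let $z\in\cE$ be real with $y=z-P_tX\in\cB(R/2)$.
\begin{enumerate}
\item[(a)] We have $|\nabla F_X(t,y)|\le n$, and the Hessian of $\Phi_X$ on $\cE$ has Euclidean operator norm at most $10/\eps$. Moreover,
\[
\big|\partial_t\Phi_X+\tfrac12\cL_\Pi\Phi_X+\tfrac12|\Pi\nabla\Phi_X|^2\big|\le n^{-10}.
\]
\item[(b)] Let $t=\ell$ and $\xi_X(z)=z-\nabla\Phi_X(\ell,z)$. Then $\|\xi_X(z)\|_\infty\le\vartheta/\sqrt n$. If $X_e=0$ and $x$ is real with $|x|\le\sqrt{n/q}$, then
\[
\big|\Phi_{X+x\one_e}(\ell,z)-\Phi_X(\ell,z)-\log\big(1+c_e\,x\,\xi_X(z)_e\big)\big|\le n^{-10}.
\]
\end{enumerate}
\end{lemma}

Given a full list of $k$ queries, call $X$ \emph{good} if it is regular and $\sqrt n\|P_\ell X\|_\infty\le\Gamma^5$ for all $\ell\le k$.

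\begin{lemma}\label{lem:avg}
Fix $k$ delocalized queries and a real $z$ in the range of $P_k$, with $\sqrt n\|z\|_\infty\le\Gamma^2$. Then
\[
\E_H\big[e^{\Phi_H(k,z)}\,1\{H\text{ is good}\}\big]\ge1-n^{-2}.
\]
\end{lemma}

The queries in Lemma~\ref{lem:avg} are fixed. This is enough for adaptive procedures, because we apply the lemma to a density, one path at a time.

\paragraph{Step 1: the ideal algorithm.}
Put $z_t=P_tH+y_t$. The $\ell$th answer equals $(\Ms+z_\ell)v_\ell$, so the queries and their number $k$ are functions of the path $z$ alone. Let $\mathbb Q$ be the law of the driftless process $dz_t=\Pi_\ell\,dW_t$. Under $\mathbb Q$ the transcript is that of $\Ms+G$, because $\Pi_\ell G$ is standard Gaussian on the range of $\Pi_\ell$ given the earlier answers.

Under $\mathbb Q$, each entry of $z_t$ is a continuous martingale with quadratic variation at most $8\Gamma/n$. Hence the set of paths
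\[
\mathcal T=\big\{\sup\nolimits_t\sqrt n\|z_t\|_\infty\le\Gamma^2\big\}
\]
has $\mathbb Q(\mathcal T)\ge1-n^{-2}$.

Let $\Omega$ be the set of pairs $(H,z)$ for which $z\in\mathcal T$ and $H$ is good for the queries of $z$. On $\Omega$, \eqref{eq:norms} gives $y_t\in\cB(R/2)$ at all times. The drift is then not clipped, and the drift of $z_t$ is $\Pi_\ell\nabla\Phi_H$. We have $\Phi_H(0,0)=0$. By Girsanov's theorem, It\^o's formula and Lemma~\ref{lem:id}(a), the density of $z$ given $H$ with respect to $\mathbb Q$ is, on $\Omega$,
\[
\exp\Big(\int\ip{\nabla\Phi_H}{dz_t}-\frac12\int|\Pi_\ell\nabla\Phi_H|^2dt\Big)=\exp\big(\Phi_H(k,z_k)+O(n^{-9})\big).
\]
Now fix a path in $\mathcal T$ and integrate over the good $H$. Lemma~\ref{lem:avg} shows that, for every set $\mathcal A$ of paths,
\[
\PP(\Omega,\ z\in\mathcal A)\ge(1-2n^{-2})\,\mathbb Q(\mathcal A\cap\mathcal T).
\]
Therefore $\PP(\Omega)\ge1-3n^{-2}$, and the law of $z$ is within $3n^{-2}$ of $\mathbb Q$.

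\paragraph{Step 2: the estimated noise.}
Let $\gamma_2(A)$ be the minimum of $\|A_1\|_{2,\infty}\|A_2\|_{2,\infty}$ over factorizations $A=A_1A_2^\top$. This is a norm, and it satisfies $\|A\|_\infty\le\gamma_2(A)$ and $\|A\circ B\|\le\gamma_2(A)\|B\|$.

\begin{lemma}\label{lem:pilot}
With probability $1-O(n^{-2})$,
\begin{equation}\label{eq:pilot}
\max\{\|H\|,\|\widehat H\|\}\le\sqrt n\log n,\qquad\gamma_2(\widehat H-H)\le\Gamma^3/\sqrt n .
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:stab}
Suppose that $H$ is regular and that \eqref{eq:pilot} holds. Then $\Psi_{\widehat H}$ satisfies \eqref{eq:hyp}, and for real $y\in\cB(R/2)$,
\[
|\nabla F_{\widehat H}(t,y)-\nabla F_H(t,y)|^2\le\Gamma^{17}n^{-0.42}.
\]
\end{lemma}

Condition on $H$, and apply \eqref{eq:girs} to the ideal and the actual diffusion, with $\delta=2\Gamma^{18}n^{-0.42}$. On $\Omega$ and \eqref{eq:pilot}, the integral in \eqref{eq:girs} is less than $\delta$. Averaging over $H$ and adding Step~1, the total error is $O(\Gamma^9n^{-0.21})$, which is at most $n^{-1/5}$. It remains to prove the four lemmas and to discretize.

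\subsection{Proof of Lemma~\ref{lem:id}}

\paragraph{Part (a).}
Lemmas~\ref{lem:reg} and \ref{lem:maj} give the gradient bound, and also $\ns{\nabla^2F_X}\le b/R=10/\eps$. The Hessian is real and symmetric, so its Euclidean norm is its spectral radius. That is at most any induced norm.

By the chain rule, the expression in (a) equals the same expression for $F_X$, evaluated at $(t,y)$. Differentiating \eqref{eq:series} in $t$ gives $\partial_t\phi_0=0$ and
\begin{equation}\label{eq:dt}
\partial_t\phi_{m+1}=-\tfrac12\cL_\Pi\phi_m-\tfrac12\sum\nolimits_{m'+m''=m}\ip{h_{m'}}{\Pi h_{m''}}.
\end{equation}
So the expression equals
\[
\tfrac12\cL_\Pi\phi_L+\tfrac12\sum_{m',m''\le L,\ m'+m''\ge L}\ip{h_{m'}}{\Pi h_{m''}}.
\]
By \eqref{eq:maj}, its modulus is at most $s_1^{-L}(n^2b+nb^2)\le n^{-10}$.

\paragraph{Part (b).}
We have $\xi_X(z)=y-\nabla F_X(\ell,y)\in\cB(R_1)$, which gives the first bound. Put $X'=X+x\one_e$ and $a=P\one_e$, so that $\ip ay=c_ey_e$ on $\cE$. By \eqref{eq:P}, $\ns{xa}\le\Gamma^4/\sqrt q\le1/2$. Since $\nabla\Psi_{X'}-\nabla\Psi_X=\psi'(x\ip ay)\,xa$, the function $\Psi_{X'}$ also satisfies \eqref{eq:hyp}.

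On $\cE$, the operator $\mathcal H_s=e^{-s\cL_P/2}$ obeys
\[
\mathcal H_s\big[\ip a\cdot f\big](y)=\big(\ip ay-s\partial_a\big)\mathcal H_sf(y),\qquad
\mathcal H_s\big[e^{x\ip a\cdot}f\big](y)=e^{x\ip ay-sx^2|a|^2/2}\,\mathcal H_sf(y-sxa).
\]
Apply it to the identity $e^{x\ip ay}e^{\Psi_{X'}(y)}=(1+x\ip ay)e^{\Psi_X(y)}$, and take logarithms. Write $F^s_X=\sum_{m\le L}s^m\phi_m$. We find that the function
\[
\omega(s)=x\ip ay-\tfrac12sx^2|a|^2+F^s_{X'}(y-sxa)-F^s_X(y)-\log\big(1+x\ip a{y-s\nabla F^s_X(y)}\big)
\]
vanishes to order $L+1$ at $s=0$.

For complex $|s|\le s_1$, we have $y-sxa\in\cB(R)$ and $y-s\nabla F_X^s(y)\in\cB(R_1)$. Thus $\omega$ is holomorphic on that disc, and \eqref{eq:maj} bounds it by $n^3$. The Schwarz lemma gives $|\omega(1)|\le n^3s_1^{-L}\le n^{-10}$. By the definition of $\Phi$, $\omega(1)$ is the quantity in (b). \qed

\subsection{Proof of Lemma~\ref{lem:avg}}

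Drop the argument $k$ from $\Phi$. List the pairs as $e_1,\dots,e_N$, and let $X^m$ be $H$ with all entries after $e_m$ set to zero. Let $\tau$ be the first $m$ for which either $X^m$ is not good, or $\sqrt n\|\xi_{X^m}(z)\|_\infty>\Gamma^3$. Put $\tau=\infty$ if there is no such $m$. Since $\Phi_0=0$, we have $\tau\ge1$.

For real $z'\in\cE$ with $\sqrt n\|z'\|_\infty\le2\Gamma^2$, define
\[
\mathcal D(z')=\prod_{m\le\tau\wedge N}\big(1+c_{e_m}H_{e_m}\,\xi_{X^{m-1}}(z')_{e_m}\big).
\]
In each factor $X^{m-1}$ is good, so $z'-PX^{m-1}\in\cB(R/2)$ and Lemma~\ref{lem:id}(b) applies. Every factor is therefore positive. It also has conditional mean one given the earlier entries. Consequently,
\begin{equation}\label{eq:tele}
\E\,\mathcal D(z')=1,\qquad\big|\log\mathcal D(z')-\Phi_{X^{\tau\wedge N}}(z')\big|\le n^{-8}.
\end{equation}
Let $\widetilde\PP$ be the law of $H$ tilted by $\mathcal D(z)$. By \eqref{eq:tele}, it suffices to prove that $\widetilde\PP(\tau\le N)=O(n^{-3})$.

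\paragraph{Step 1: every $X^m$ is good.}
Under $\widetilde\PP$, given the earlier entries, $H_e$ has density $1+c_e\xi_ex$ with respect to its original law. Here $|\xi_e|\le\Gamma^3/\sqrt n$, and $\xi_e=0$ after time $\tau$. The conditional mean of $H_e$ is thus at most $\Gamma^3/\sqrt n$ in modulus. The conditional mean of $c_eH_e^2$ is within $\eta=\Gamma^3/\sqrt q$ of $S_e^\star$. The conditional fourth moment of $H_e$ is $O(n/q)$.

For $X^m$, take $S$ in \eqref{eq:reg} to be $S^\star$ restricted to $e_1,\dots,e_m$. As $m$ varies, split each of the following quantities into a predictable part and a martingale. Using $\sum_jV_jV_j^\top=I$ and \eqref{eq:P}, we have these bounds up to absolute constants:
\[
\begin{array}{c|ccc}
&\text{predictable part}&\text{increments}&\text{quadratic variation}\\\hline
D-S\text{ and its row sums}&n\eta&n/q&n^2/q\\
K_i(D-S)&\eta&\Gamma/q&\Gamma/q\\
\sqrt n\,(P_\ell X^m)_e&\Gamma^4&\Gamma/\sqrt q&\Gamma
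\end{array}
\]
Freedman's inequality and a union bound over $i$, $\ell$ and $e$ show that every $X^m$ is good, with $\widetilde\PP$-probability $1-O(n^{-3})$.

\paragraph{Step 2: the field $\xi$ stays small.}
Let $\lambda=\pm\sqrt nP\one_e$. By \eqref{eq:P}, $|\lambda|^2\le2\Gamma$ and $\sqrt n\|\lambda\|_\infty\le3\Gamma$. The ratio $\mathcal D(z+\lambda)/\mathcal D(z)$ has mean one under $\widetilde\PP$. Write $X=X^{\tau\wedge N}$. By Markov's inequality and \eqref{eq:tele}, with $\widetilde\PP$-probability $1-O(n^{-4})$,
\[
\Phi_X(z+\lambda)-\Phi_X(z)\le7\log n\qquad\text{for all }e\text{ and both signs}.
\]
If $X$ is good, Taylor's formula and the Hessian bound give $\ip\lambda{\nabla\Phi_X(z)}\le7\log n+10\Gamma/\eps$. The left side equals $\pm\sqrt n\,c_e(z-\xi_X(z))_e$. Hence $\sqrt n\|\xi_X(z)\|_\infty=O(\Gamma^2)<\Gamma^3$.

On the events of Steps 1 and 2, neither stopping condition holds at time $\tau\wedge N$. So $\tau=\infty$. \qed

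\subsection{Proof of Lemma~\ref{lem:pilot}}

Let $h_0=C\sqrt{n\log n}$ with $C$ large. Freedman's inequality gives $\|H\|\le h_0$ with probability $1-n^{-10}$.

\paragraph{Step 1: powers of $H$.}
Put $\nu=\lceil4\log n\rceil$. Let $m_s$ be the supremum of
\[
\big\|\,|(H^s\Us)_i|\,1\{\|H\|\le h_0\}\big\|_{L^\nu}
\]
over all $i$ and all noise laws satisfying Assumption~\ref{as:noise}. Let $H^{(i)}$ be $H$ with row and column $i$ set to zero. Let $g_i$ be row $i$ of $H$ with its diagonal entry set to zero, and let $\mathbf e_i$ be the $i$th basis vector. Splitting each walk at its last visit to $i$ gives
\[
\mathbf e_i^\top H^s=(H^s)_{ii}\,\mathbf e_i^\top+\sum_{a<s}(H^a)_{ii}\,g_i^\top(H^{(i)})^{s-1-a}.
\]
The vector $g_i$ is independent of $H^{(i)}$, and $\|H^{(i)}\|\le\|H\|$. For a fixed matrix $Z$, the Hilbert-space Bernstein inequality \cite{Pin} gives
\[
\big\|\,|g_i^\top Z|\,\big\|_{L^\nu}\lesssim\big(\sqrt{n\nu}+\nu\sqrt{n/q}\big)\|Z\|_{2,\infty}.
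\]
Taking a maximum over rows costs a factor $n^{1/\nu}\le2$ in $L^\nu$. Hence $m_s\le h_0^sm_0+\sum_{a<s}h_0^{a+1}m_{s-1-a}$, and induction gives $m_s\le(2h_0)^sm_0$. Put $h=2\mathrm eh_0$. By Markov's inequality and a union bound, with probability $1-O(n^{-3})$,
\[
\|H^s\Us\|_{2,\infty}\le h^s\sqrt{\Gamma/n}\qquad\text{for all }s\ge0 .
\]

\paragraph{Step 2: expansion of $\widehat M$.}
Let $h_1=\sqrt n\log n$, so that $h_1\ge4h$ and $\|\widehat H\|\le h_1$. Write $\widehat M=\widehat U\widehat\Lambda\widehat U^\top$, and put $Y=U^{\star\top}(\widehat U-H\widehat U\widehat\Lambda^{-1})$. Then $\|Y\|\le5/4$, and the eigenvalue equation reads $\widehat U=\Us Y+H\widehat U\widehat\Lambda^{-1}$. Iterating it gives
\[
\widehat M=\sum_{s,t\ge0}H^s\Us\,Y\widehat\Lambda^{1-s-t}Y^\top\,U^{\star\top}H^t .
\]
The terms with $s+t\ge1$ sum to a matrix with spectral norm $O(h)$ and $\gamma_2$ norm $O(h\Gamma/n)$. The rest of $\widehat M-\Ms$ is $\Us(Y\widehat\Lambda Y^\top-\Lambda^\star)U^{\star\top}$. Its spectral norm is $O(h_1)$, because $\|\widehat M-\Ms\|\le2h_1$. Its $\gamma_2$ norm is therefore $O(h_1\Gamma/n)$. Since $\widehat H-H=\Ms-\widehat M$, the lemma follows. \qed

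\subsection{Proof of Lemma~\ref{lem:stab}}

Put $\Xi=\widehat H-H$ and $\chi=\Psi_{\widehat H}-\Psi_H$. We first show that on $\cB(R_1)$,
\begin{equation}\label{eq:chi}
\ns{\nabla\chi}\le\Gamma^8\vartheta/\sqrt n,\qquad|\chi|\le\Gamma^7\vartheta^3 .
\end{equation}
On this ball, $|H_ey_e|$ and $|\widehat H_ey_e|$ are at most $1/2$. So $\nabla\chi=PA$ with $|A_e|\lesssim|\Xi_e|(|H_e|+|\Xi_e|)|y_e|$. Regularity gives $\|H\|_1\le2n$, and thus $\|A\|_1\lesssim\Gamma^3\vartheta$. The first bound now follows from \eqref{eq:P}.

The quadratic part of $\chi$ is $-\frac14\sum_{i,j}D'_{ij}y_{ij}^2$, where $D'_e=c_e\Xi_e(H_e+\widehat H_e)$. By \eqref{eq:pilot}, $\|D'\|\lesssim\Gamma^4$. The matrix $y\circ y$ has rank at most $4\Gamma^2$ and Frobenius norm at most $\vartheta^2$. Its nuclear norm is thus at most $2\Gamma\vartheta^2$, and the quadratic part is $O(\Gamma^5\vartheta^2)$. The remainder of $\chi$ is
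\[
\lesssim\|\Xi\|_\infty\|y\|_\infty^3\sum\nolimits_e(|H_e|+|\Xi_e|)^2\lesssim\Gamma^3\vartheta^3 .
\]
This proves \eqref{eq:chi}.

Let $F^\zeta$ be the truncated series started from $\phi_0=\Psi_H+\zeta\chi$. It is a polynomial in $\zeta$. By Lemma~\ref{lem:reg} and \eqref{eq:chi}, hypothesis \eqref{eq:hyp} holds for all complex $|\zeta|\le\zeta_0:=\sqrt n/(2\Gamma^8\vartheta)$, and $\zeta_0\ge1$. Put $\delta F=F^1-F^0$. On $\cB(R)$, \eqref{eq:maj} and the Schwarz lemma give
\[
\ns{\nabla\delta F}\le2b/\zeta_0 .
\]
The derivatives $\partial_\zeta\phi_m$ satisfy \eqref{eq:transport} with $f_0=\chi$. Integrating over $0\le\zeta\le1$, we obtain $|\delta F|\le2\Gamma^7\vartheta^3$ on $\cB(R)$.

Finally, fix a real $y\in\cB(R/2)$, and let $x=\nabla\delta F(y)$. Cauchy's estimate in the direction $x$ gives
\[
|x|^2=D\delta F(y)[x]\le\frac{2\ns x}R\cdot2\Gamma^7\vartheta^3\le\Gamma^{17}\vartheta^4n^{-1/2}\le\Gamma^{17}n^{-0.42}.
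\]
This is the claim. \qed

\subsection{Polynomial running time}\label{app:time}

Direct evaluation of \eqref{eq:rec} is too slow, so we estimate the drift by sampling. Leibniz's rule, applied to \eqref{eq:transport} for $h_{m+1}$, writes $D^jh_{m+1}(y)[x_1,\dots,x_j]$ as a weighted sum of the terms
\[
\E D^{j+2}h_m[g,g,x_1,\dots,x_j]\qquad\text{and}\qquad D^{|I|+1}h_{m'}\big[x_I,\ \Sigma D^{j-|I|}h_{m''}[x_{I^c}]\big],
\]
where $I\subset\{1,\dots,j\}$ and $m'+m''=m$. Choose one term with probability proportional to its contribution to $w_{m+1,j}$, and divide it by that probability. Draw $g$ if it is needed, and estimate the inner derivatives recursively with fresh randomness. The derivatives of $h_0$ are explicit.

One estimate of $h_m$ makes at most $2m+1$ calls, each of polynomial cost. By induction and \eqref{eq:Pt}, it is unbiased. Under \eqref{eq:hyp}, the estimate of $D^jh_m[x_1,\dots,x_j]$ has root mean square norm at most $j!\,w_{m,j}\prod_i\ns{x_i}$. Since $\sum_{m\le L}w_{m,0}\le b$, averaging $n^5$ estimates gives $\nabla F_{\widehat H}$ with mean square Euclidean error at most $n^{-3}$.

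We run the Euler scheme for \eqref{eq:sde} with step $n^{-10}$, using these estimates and the same clipping. Given the sampling randomness, this is a diffusion with a bounded, piecewise constant drift. Compare it with the ideal diffusion by \eqref{eq:girs}. On $\Omega$ and \eqref{eq:pilot}, the exact drift is $n$-Lipschitz in $(t,y)$ on each unit time interval. This follows from \eqref{eq:dt} and the bound $w(s_1,R)\le b$. So along the ideal path, on these events, the integrated squared error from sampling and discretization has mean $O(n^{-2})$. It exceeds $n^{-1}$ with probability $O(n^{-1})$. The total error remains $O(\Gamma^9n^{-0.21})$, which completes the proof of Theorem~\ref{thm:main}. \qed

\section{Proof for Gaussian eigenpairs (Theorem~\ref{thm:pca})}

We exhibit a $\Gamma^8$-delocalized procedure that, when run on $A_0=\Ms+\bar\sigma G$, gives the required law up to $O(\Gamma n^{-2})$. The result then follows from Theorem~\ref{thm:main} with $\Gamma^8$ in place of $\Gamma$, which only changes $C_0$.

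The procedure draws GOE matrices $G'_1,\dots,G'_d$, with average $\bar G'$. The matrices $A_0+\bar\sigma\sqrt d\,(G_j'-\bar G')$ are independent copies of $\Ms+\bar\sigma\sqrt d\,G$, and a product with any of them costs one query. We treat each copy in the same way. Rescale one copy to $A=\Ms+G$, so that $\lambda^\star_{\min}\ge(1+\eps)\sqrt n$ and $\|\Ms\|\le e^\Gamma$. All events below have probability $1-O(n^{-2})$.

We use two published facts. By rigidity \cite{EYY}, the eigenvalues of $G/\sqrt n$ lie within $n^{-1/2}$ of the semicircle quantiles. By the Hanson--Wright inequality \cite{RV} and a net argument, if $Z$ is a standard Gaussian matrix with at most $n$ rows and $r$ columns, and $K$ is fixed and symmetric, then
\begin{equation}\label{eq:hw}
\|Z^\top KZ-(\tr K)I\|\lesssim\|K\|\big(\sqrt{n(r+t)}+r+t\big)\quad\text{with probability }1-e^{-t}.
\end{equation}

\paragraph{Step 1: separation from the bulk.}
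Write $G$ in blocks along $\Us$ and its orthogonal complement, and put $\mathcal R(x)=(x-G_{22})^{-1}$. For $|x|>\|G\|$, the Schur complement of $A-x$ is
\begin{equation}\label{eq:schur}
\Lambda^\star+E(x)-\varphi(x)I,\quad\varphi(x)=x-\tr\mathcal R(x),\quad E(x)=G_{11}+G_{21}^\top\mathcal R(x)G_{21}-\tr\mathcal R(x)\,I .
\end{equation}
Take $x=\pm(\theta+1/\theta)\sqrt n$ with $\theta=1+\eps/2$. The two facts above give $\varphi(x)=\pm\theta\sqrt n+O(n^{1/4})$ and $\|E(x)\|\le n^{1/4}$. By Sylvester's law of inertia, $A$ has $r$ eigenvalues of modulus at least $(2+\eps^2/5)\sqrt n$. By Weyl's inequality, the others have modulus at most $\|G\|\le(2+\eps^2/10)\sqrt n$.

\paragraph{Step 2: subspace iteration.}
Start from a uniformly random $r$-dimensional subspace, and multiply by $A$ a total of $\lceil\Gamma^5\rceil$ times. Let $U'$ be an orthonormal basis of the result, and compute $S'=U'^\top AU'$. The tangent of the largest angle to the leading eigenspace starts below $n^5$. Each step multiplies it by at most $1-\eps^2/30$. So the leading eigenspace has an orthonormal basis $U$ such that, with $S=U^\top AU$,
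\begin{equation}\label{eq:close}
\|U'-U\|_{\rm F}+\|S'-S\|_{\rm F}\le e^{-\Gamma^2}.
\end{equation}

All $d$ copies together use $k\le2\Gamma^7$ queries. The law of their span is invariant under orthogonal maps that fix $\Us$. The projection of this span onto the complement of $\Us$ is therefore a uniformly random subspace, given its dimension. The tail bound for the beta distribution gives $n\|V\|_{2,\infty}^2\lesssim\Gamma+k+\log n$. Thus the procedure is $\Gamma^8$-delocalized outside an event of probability $O(n^{-2})$, on which we stop it.

\paragraph{Step 3: from closeness to total variation.}
Let $\delta=e^{-10\Gamma}$. Draw a standard Gaussian $n\times r$ matrix $Z$ and an $r\times r$ GOE matrix $G_r$. Define
\[
\mathcal S(U,S)=\check U(S+\delta G_r)\check U^\top,
\]
where $\check U$ is the orthonormal polar factor of $U+\delta Z$. The procedure outputs $\mathcal S(U',S')$. By \eqref{eq:close}, its law is within $e^{-\Gamma^2}/\delta\le n^{-2}$ of that of $\mathcal S(U,S)$. The latter law does not depend on the choice of the basis $U$. It remains to compare it with the law of $[A]_r=USU^\top$.

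Choose uniformly random bases of the leading eigenspace and of its complement, and write $A=O\operatorname{diag}(S,B)O^\top$. By Weyl's integration formula, the density of $(O,S,B)$ with respect to Haar and Lebesgue measure is proportional to
\[
\exp\big(-\tfrac14\|A-\Ms\|_{\rm F}^2\big)\prod_{i,j}|\lambda_i(S)-\lambda_j(B)|\quad\text{on the set }\big\{\|B\|<\min\nolimits_i|\lambda_i(S)|\big\}.
\]
We may replace $Z$ by $OZ$. Then $\check U$ consists of the first $r$ columns of $OO_Z$. Here $O_Z$ is an orthogonal matrix that depends only on $Z$, with $\|O_Z-I\|\lesssim n\delta$ when $\|Z\|_{\rm F}\le n$.

Fix $Z$ and $G_r$ with Frobenius norms at most $n$. The map $(O,S,B)\mapsto(OO_Z,S+\delta G_r,B)$ preserves the reference measure. On the event of Step~1, it moves $A$ by $O(n^2e^\Gamma\delta)$ in Frobenius norm, and every factor $|\lambda_i(S)-\lambda_j(B)|$ is at least $1$. It therefore changes the log-density by at most $n^{-2}$, and it changes the law by $O(n^{-2})$ in total variation. \qed

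\section{Proof for polynomial functionals (Theorem~\ref{thm:poly})}

By Theorem~\ref{thm:pca}, we may work with independent Gaussian copies $A_1,\dots,A_{d+1}$. Rescale each to $A=\Ms+G$, and write $\Delta$ for the rescaled gap. Then $\lambda^\star_{\min}\ge C\sqrt n$ and $\Delta\ge C\sqrt{r+\log n}$, with $C$ as large as we wish.

\paragraph{Step 1: empirical gap and overlap.}
Expand $\mathcal R(x)$ in powers of $G_{22}/x$, and apply \eqref{eq:hw} to the $s$th power with $t=3\log n+s$. With probability $1-O(n^{-2})$, we have $\|G\|\le3\sqrt n$, and for all $|x|\ge\lambda^\star_{\min}/2$,
\[
\|E(x)\|\le e_0\lesssim\sqrt{r+\log n},\qquad1\le\varphi'(x)\le2 .
\]
Let $\lambda_1\ge\dots\ge\lambda_r$ be the nonzero eigenvalues of $[A]_r$. Weyl's inequality gives $|\lambda_k-\lambda_k^\star|\le3\sqrt n$. Inertia in \eqref{eq:schur} gives $|\varphi(\lambda_k)-\lambda_k^\star|\le e_0$. Hence $\lambda_l$ is at distance at least $\Delta/4$ from the rest of the spectrum of $A$.

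Let $u$ be its eigenvector, and put $\alpha=U^{\star\top}u$. The vector $\alpha$ lies in the kernel of the Schur complement at $x=\lambda_l$, so $|(\Lambda^\star-\lambda_l^\star I)\alpha|\le2e_0$. Also $1-|\alpha|^2\le9n/\lambda_l^2$. We can therefore sign $u=u(A)$ so that $u^\top u_l^\star\ge0.9$.

\paragraph{Step 2: no bias and small variance.}
On the set of matrices with this gap and this overlap, the map $A\mapsto u(A)$ is $O(1/\Delta)$-Lipschitz, by the Davis--Kahan theorem \cite{YWS}. By Kirszbraun's theorem, it extends to an $O(1/\Delta)$-Lipschitz map $w$ from $\Sn$ into the unit ball.

The reflection $O=2u_l^\star u_l^{\star\top}-I$ preserves that set, and also the law of $A$. Replacing $w(A)$ by $\frac12\big(w(A)+Ow(OAO)\big)$, we may assume that $w(OAO)=Ow(A)$. Then $\E w(A)=\rho u_l^\star$ for some $\rho\ge0.8$. By independence,
\[
\E\,T\big(w(A_1),\dots,w(A_d)\big)=\rho^df(u_l^\star),\qquad\E\,w(A_1)^\top w(A_{d+1})=\rho^2 .
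\]
By the Gaussian Poincar\'e inequality, both statistics have variance $O(d/\Delta^2)$.

On the event of Step~1, the inner products of the vectors $w(A_j)$ are at least $0.6$. So $\tilde u_j=\pm w(A_j)$ with one common sign. Chebyshev's inequality, applied to the numerator and denominator of $\widehat f$, completes the proof. \qed

\end{document}
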